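\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{ques}[prop]{Question}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{expl}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\BSpin}{B\mathrm{Spin}}
\newcommand{\fr}{\mathrm{fr}}

\begin{document}

\title{Domination by Towers of Surface Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every closed oriented manifold of dimension $n\geq 2$ is shown to admit a map of positive degree from an iterated surface bundle, with the degree depending only on $n$. This answers Gromov's topological version of a question of Bogomolov. In dimension four we obtain a map of degree one from a surface bundle over the surface of genus two, and in dimensions five and six we determine when degree one is possible.
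\end{abstract}

\maketitle

\section{Introduction}

A closed oriented manifold $N$ \textit{dominates} a closed oriented manifold $M$ of the same dimension if there is a continuous map $N\to M$ of non-zero degree. Bogomolov asked whether every projective variety is dominated, in the algebraic sense, by a variety that is smoothly fibered in curves (see \cite{BH00}). Buonerba and Bogomolov \cite{BB17} conjecture that one can even find a tower of such fibrations. Gromov \cite{Gro09} posed the following topological version:

\begin{ques}[Gromov]\label{gromov}
Is every closed oriented $n$-manifold dominated by a closed oriented $n$-manifold which fibers smoothly over a manifold of dimension $n-2$?
\end{ques}

For $n=3$ the answer is yes by a theorem of Sakuma \cite{Sak81}. Trivial bundles do not suffice: Kotschick and L\"oh \cite{KL09} showed that no negatively curved manifold is dominated by a non-trivial product. If singular fibers are allowed, there are general existence theorems, such as \cite{dJ96} for varieties and \cite{EF06, Bay06} for $4$-manifolds. Other classes of manifolds that dominate all manifolds of their dimension are given in \cite{Gai13, FP21}. To our knowledge, Question \ref{gromov} has not been answered for any $n\geq 4$.

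We answer it in all dimensions, in the stronger form that corresponds to the conjecture of \cite{BB17}. By a \textit{tower} of dimension $n$ we mean a closed connected oriented manifold $T_n$ with a sequence of smooth oriented fiber bundles
\[
T_n\to T_{n-2}\to T_{n-4}\to\cdots
\]
which ends with a point or a circle, and whose fibers are closed connected surfaces of genus at least two.

\begin{thm}\label{main}
For every $n\geq 2$ there is a positive integer $c_n$, with no prime factor larger than $(n+1)/2$, that has the following property. For every path-connected space $X$ and every $\alpha\in H_n(X;\bZ)$ there are a tower $T$ and a map $f:T\to X$ such that $f_*[T]=c_n\alpha$. In particular, every closed connected oriented $n$-manifold admits a map of degree $c_n$ from a tower.
\end{thm}

The deep input to Theorem \ref{main} is a theorem of Galatius and Randal-Williams \cite{GRW10} on moduli spaces of surfaces. It extends results of Madsen--Weiss \cite{MW07} and Cohen--Madsen \cite{CM09} to surfaces in a space with arbitrary fundamental group.

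In dimension four we give a direct construction, independent of these results, with a sharp conclusion:

\begin{thm}\label{four}
For every path-connected space $X$ and every $\alpha\in H_4(X;\bZ)$ there are a surface bundle $E$ over the closed surface of genus two, with connected fibers of genus at least two, and a map $f:E\to X$ such that $f_*[E]=\alpha$. In particular, every closed connected oriented $4$-manifold admits a map of degree one from such a bundle.
\end{thm}

The genus of the base cannot be lowered, and the genus of the fiber cannot be bounded (Examples \ref{base} and \ref{fiber}).
\medskip

From dimension five on there is an obstruction to degree one. In the first two cases it is the only one:

\begin{thm}\label{spinc}
Let $M$ be a closed connected oriented smooth $n$-manifold.
\begin{enumerate}
\item If $M$ admits a map of odd degree from a tower, then $M$ is spin$^c$.
\item If $n=5$ or $6$ and $M$ is spin$^c$, then $M$ admits a map of degree one from a tower.
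\end{enumerate}
\end{thm}

Degree one is also possible for stably parallelizable manifolds of any dimension (see Theorem \ref{refined}).
\medskip

Together with a theorem of Gaifullin, Theorem \ref{main} shows that up to finite covers one tower is enough:

\begin{thm}\label{universal}
For every $n\geq 2$ there is a tower $T$ of dimension $n$ such that every closed connected oriented $n$-manifold is dominated by a connected finite cover of $T$.
\end{thm}

Our bundles and maps are not holomorphic, and we make no claim about the algebraic conjecture.

\subsection*{Structure of the paper}
Section \ref{construction} contains the constructions. In Section \ref{singular} we represent a $4$-dimensional class by an achiral Lefschetz fibration and remove the singular fibers. Each vanishing cycle is placed in a subsurface of genus three that maps null-homotopically to the target, and its Dehn twist is cancelled inside that subsurface. Section \ref{genus} reduces the base to genus two. In Section \ref{background} we construct surface bundles in any dimension whose base is stably parallelizable. This property of the base allows the construction to be repeated without raising the degree.

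Section \ref{tangent} provides manifolds to which that construction applies, and Theorems \ref{main}, \ref{four} and \ref{spinc} follow in Section \ref{pf}. Theorem \ref{universal} and the examples are in Section \ref{applications}.

\subsection*{Notation}
Homology has integer coefficients unless others are shown. The space $X$ is path-connected, with base point $*$. Bundles and their bases are smooth and oriented. We write $\Sigma_g$ for the closed connected oriented surface of genus $g$, and $\Sigma_{g,b}$ for the same surface with $b$ open discs removed.

\section{Construction of Bundles}\label{construction}

It is convenient to work with fibers that have one boundary circle.

\begin{defn}\label{pointed}
Let $B$ be a closed connected oriented $(n-2)$-manifold. A \textit{pointed bundle in $X$} over $B$ is a bundle $E\to B$ with fiber $\Sigma_{g,1}$, together with a trivialization $\partial E=B\times S^1$ and a map $f:(E,\partial E)\to (X,*)$. Its \textit{class} is $f_*[E,\partial E]\in H_n(X,*)=H_n(X)$.
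\end{defn}

The \textit{closure} $\hat E=E\cup (B\times D^2)$ is a $\Sigma_g$-bundle over $B$. We extend $f$ to $\hat E$ by the constant map. Then $f_*[\hat E]$ is the class of the pointed bundle.

\subsection{Removing singular fibers}\label{singular}

An \textit{achiral Lefschetz fibration} is a smooth map from a compact oriented $4$-manifold onto an oriented surface which is a fiber bundle except at finitely many interior critical points. Near each of these it is given by $(z,w)\mapsto zw$ in complex coordinates, which need not respect the orientation. We may assume that the critical points lie in distinct fibers. If the base is a disc and the fibers have boundary, the fibration induces an open book on the boundary of the total space.

\begin{thm}[Etnyre--Fuller \cite{EF06}; Baykur \cite{Bay06}]\label{matching}
Every closed connected oriented smooth $4$-manifold is the union of two compact $4$-dimensional submanifolds along their common boundary, such that both carry achiral Lefschetz fibrations over the disc, with connected fibers with non-empty boundary, and the two induced open books agree.
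\end{thm}

\begin{lem}\label{lefschetz}
Let $\alpha\in H_4(X)$. There are an achiral Lefschetz fibration $p:Y\to S^2$, whose regular fiber $\Sigma$ is connected with one boundary circle, and a map $f:Y\to X$ with the following properties.
\begin{enumerate}
\item There is a trivial subbundle $R\times S^2\subset Y$ which contains $\partial Y$, with $R\cong\Sigma_{3,2}$.
\item $f(R\times S^2)=*$ and $f_*[Y,\partial Y]=\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite{Tho54} we have $\alpha=u_*[M]$ for a closed connected oriented smooth $4$-manifold $M$ and a map $u:M\to X$. Apply Theorem \ref{matching} to $M$, and let $F$ be the page of the open book. Glue the two pieces only along the complement of the neighborhood $\partial F\times D^2$ of the binding. The result is an achiral Lefschetz fibration $W\to S^2$ with fiber $F$ and $\partial W=\partial F\times S^2$. We recover $M$ by inserting $\partial F\times D^2\times[0,1]$ between the two copies of that neighborhood, so
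\[
M=W\cup(\partial F\times D^3).
\]

Let $Y_0=W\cup(F\times S^2)$, glued along $\partial F\times S^2$. It is an achiral Lefschetz fibration over $S^2$ whose fiber is the double of $F$. Let $\iota:F\to W$ be the inclusion of the fiber over a regular value $s_0$. The inclusion $\partial F\times S^2\to M$ is homotopic within $\partial F\times D^3$ to the map $(x,s)\mapsto (x,s_0)$. We extend the inclusion of $W$ to a map $Y_0\to M$ by using this homotopy on a collar of $\partial F\times S^2$, and the map $(x,s)\mapsto\iota(x)$ on the remaining copy of $F\times S^2$. The added part maps into $(\partial F\times D^3)\cup\iota(F)$. Hence a general point of $W$ has a single preimage, and $Y_0\to M$ has degree one.

Compose this map with $u$, and choose a disc $U\subset F$ outside the collar. After a homotopy of $u\circ\iota$ supported near $U$, the map $Y_0\to X$ sends $U\times S^2$ to $*$. Replace $U\times S^2$ by $R\times S^2$, attached along one of the two boundary circles of $R$, and send it to $*$. This gives $Y$ and $f$, and it does not change the class.
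\end{proof}

Trading singular fibers for handles of the base by means of commutator relations is a known way to build surface bundles; see \cite{EKKOS02}. Here we have to do it without losing the map to $X$. We use the fact that the mapping class group of $\Sigma_{g,b}$, with the boundary fixed pointwise, is perfect for $g\geq 3$ (see \cite{Pow78, Kor02}).

\begin{prop}\label{remove}
Every $\alpha\in H_4(X)$ is the class of a pointed bundle in $X$ over a closed surface, with fiber of genus at least three.
\end{prop}

\begin{proof}
Take $p:Y\to S^2$ and $f$ from Lemma \ref{lefschetz}. Let $D$ be a small closed disc around a critical value, and identify $\Sigma$ with a fiber over $\partial D$. The critical point has a contractible neighborhood
\[
N_A=\{(z,w):|z|\leq 1,\ |w|\leq 1,\ |zw|\leq\epsilon\}\subset p^{-1}(D),
\]
which is disjoint from $R\times D$ and meets $\Sigma$ in an annulus $A$. The rest of $p^{-1}(D)$ is a fiber bundle over $D$. So there is a decomposition over $D$
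\[
p^{-1}(D)=N_A\cup\bigl(\overline{\Sigma\setminus A}\times D\bigr)
\]
which extends the given trivialization of $R\times D$.

Choose $R'\cong\Sigma_{3,1}$ in the interior of $R$. Since $\Sigma$ is connected, we can join $R'$ to $A$ by a band in the interior of $\Sigma$. The union of $R'$, $A$ and the band is a subsurface $P\cong\Sigma_{3,2}$. Put
\[
N_P=N_A\cup\bigl(\overline{P\setminus A}\times D\bigr).
\]
The inclusion $R'\times D\to N_P$ is a homotopy equivalence, and $f$ is constant on $R'\times D$. Hence $f|_{N_P}$ is null-homotopic. The sets $N_P$ for the different critical values are disjoint from each other and from $\partial Y$. By the homotopy extension property, we may change $f$ by a homotopy relative to $\partial Y$ so that $f(N_P)=*$ for all of them.

Over $\partial D$ the set $N_P$ is a $P$-bundle, trivialized along $\partial P$. Its monodromy is a Dehn twist about the core of $A$. This is a product of commutators in the mapping class group of $P$. Therefore the bundle extends to a $P$-bundle $Q\to S$, trivialized along $\partial P$, where $S$ is a compact connected oriented surface with $\partial S=\partial D$. We replace $p^{-1}(D)\to D$ by the $\Sigma$-bundle
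\[
Q\cup\bigl(\overline{\Sigma\setminus P}\times S\bigr)\to S,
\]
which agrees with it over $\partial D$. Doing so at every critical value, we obtain a $\Sigma$-bundle $E$ over a closed connected surface, with trivialized boundary.

Choose a map $c:S\to D$ which is the identity on the boundary. Define $f':E\to X$ to be $f$ on the unchanged part, $f\circ(\mathrm{id}\times c)$ on $\overline{\Sigma\setminus P}\times S$, and $*$ on $Q$. These definitions agree on the overlaps because $f(N_P)=*$.

It remains to compare the classes. Let $K\subset Y$ be the union of $\partial Y$ and all the $N_P$. Then $f$ factors through a map $Y/K\to X$, and $f'$ is the composite of that map with a map $E\to Y/K$. Since $Y\setminus K$ is a connected oriented manifold, $H_4(Y/K)\cong\bZ$, and a class is determined by its local degree at any one point of $Y\setminus K$. At a point over the complement of the discs $D$, both $Y\to Y/K$ and $E\to Y/K$ have local degree one. Thus $f'_*[E,\partial E]=f_*[Y,\partial Y]=\alpha$.
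\end{proof}

\subsection{Lowering the genus of the base}\label{genus}

\begin{prop}\label{genustwo}
Suppose that $\alpha\in H_4(X)$ is the class of a pointed bundle with fiber of genus $g$. Then $\alpha=f'_*[E']$ for a map $f':E'\to X$, where $E'$ is a bundle over $\Sigma_2$ whose fiber is a closed connected surface of genus greater than $g$.
\end{prop}

\begin{proof}
Let $p:E\to B$ and $f$ be the pointed bundle. Pulling it back along a map of degree one does not change its class, so we may assume that $B$ has genus $k+1\geq 2$. There is then a regular covering $q:B\to\Sigma_2$ with group $\bZ/k$. Let $\bZ/k$ act freely by translations on a torus $C$, and form the torus bundle
\[
G=(B\times C)/(\bZ/k)\to\Sigma_2.
\]
Choose a closed disc $U\subset C$ disjoint from its other translates. Then $B\times U$ embeds in $G$ and meets each fiber in $k$ disjoint discs. Define
\[
E'=\overline{G\setminus(B\times U)}\cup_{B\times S^1}E.
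\]
The projection of $G$ and the map $q\circ p$ fit together to a bundle projection $E'\to\Sigma_2$. Its fiber is the connected sum of $C$ and $k$ copies of $\Sigma_g$. Orient $E'$ compatibly with $E$, and extend $f$ by the constant map to $f':E'\to X$. Then $f'_*[E']=f_*[E,\partial E]=\alpha$.
\end{proof}

\subsection{Surfaces in a background space}\label{background}

Now let $X$ be a connected finite CW complex. Pointed bundles in $X$ are classified by the space
\[
\cS(X)=\coprod_{g\geq 0}\mathrm{Map}\bigl((\Sigma_{g,1},\partial),(X,*)\bigr)/\!\!/\,\mathrm{Diff}_\partial(\Sigma_{g,1}),
\]
where $/\!\!/$ is the homotopy quotient. Boundary connected sum makes $\cS(X)$ a homotopy associative and homotopy commutative $H$-space.

Let $\mathbf{A}(X)=MTSO(2)\wedge X_+$. This is the Thom spectrum over $\CP^\infty\times X$ of the negative of the universal oriented plane bundle. The Thom isomorphism and the projection to $X$ give a homomorphism
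\[
\tau:H_{n-2}(\mathbf{A}(X))\cong H_n(\CP^\infty\times X)\to H_n(X).
\]
Let $B$ be a closed oriented $(n-2)$-manifold. A map $\beta:B\to\Omega^\infty\mathbf{A}(X)$ is adjoint to a map of spectra $\beta^\flat:\Sigma^\infty B_+\to\mathbf{A}(X)$, and we put
\[
\Phi(B,\beta)=\tau(\beta^\flat_*[B])\in H_n(X).
\]
This depends only on the homology class $\beta_*[B]$. If $n\geq 3$, it is unchanged when $\beta$ is translated by a point of $\Omega^\infty\mathbf{A}(X)$. Indeed, translation adds to $\beta^\flat$ a map which factors through the sphere spectrum, and such a map is zero on $H_{n-2}$.

Let $(E,f)$ be a pointed bundle over $B$, and let $T_v$ be the vertical tangent bundle of $\hat E$. The fiberwise Pontryagin--Thom collapse, followed by the map induced by $T_v$ and $f$, is a map of spectra
\[
\Sigma^\infty B_+\to \hat E^{-T_v}\to\mathbf{A}(X).
\]
In the universal case this defines a map $a:\cS(X)\to\Omega^\infty\mathbf{A}(X)$. The collapse sends $[B]$ to the class that corresponds to $[\hat E]$ under the Thom isomorphism. So if $b:B\to\cS(X)$ classifies $(E,f)$, then
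\begin{equation}\label{class}
\Phi(B,a\circ b)=f_*[\hat E].
\end{equation}

\begin{thm}[Galatius--Randal-Williams \cite{GRW10}]\label{grw}
After translation by a constant, $a$ is a map of $H$-spaces, and it induces an isomorphism
\[
H_*(\cS(X))[\pi_0(\cS(X))^{-1}]\xrightarrow{\ \cong\ }H_*(\Omega^\infty\mathbf{A}(X)).
\]
\end{thm}

The results of \cite{GRW10} hold for any tangential structure on surfaces whose classifying space is path-connected and which exists on $S^2$. Theorem \ref{grw} is the case $BSO(2)\times X\to BO(2)$. There is no hypothesis on $\pi_1(X)$, because all of $\pi_0(\cS(X))$ is inverted.

\begin{defn}
An oriented smooth $n$-manifold $N$ is \textit{stably of rank two} if
\[
TN\oplus\bR^{r+2}\cong L\oplus\bR^{r+n}
\]
for some oriented plane bundle $L$ on $N$ and some $r\geq 0$.
\end{defn}

Every stably parallelizable manifold has this property.

\begin{prop}\label{step}
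Let $N$ be a closed connected manifold of dimension $n\geq 3$ which is stably of rank two. Then there are a closed connected stably parallelizable $(n-2)$-manifold $B$, a bundle $\hat E\to B$ with fiber $\Sigma_g$ for some $g\geq 2$, and a map $\hat E\to N$ of degree one.
\end{prop}

\begin{proof}
We take $X=N$ and write $\cS=\cS(N)$, $\mathbf{A}=\mathbf{A}(N)$. By hypothesis $N^{-TN}\simeq\Sigma^{2-n}N^{-L}$. Hence the Pontryagin--Thom collapse of $N$, followed by the map induced by $L$ and $\mathrm{id}_N$, is a map of spectra
\[
S^{n-2}\to N^{-L}\to\mathbf{A}.
\]
Let $z:S^{n-2}\to\Omega^\infty\mathbf{A}$ be its adjoint. The collapse has degree one, so with a suitable orientation of the sphere we have $\Phi(S^{n-2},z)=[N]$.

The space $\cS$ has countably many components. Choose points $s_1,s_2,\dots$ of $\cS$ among which every component occurs infinitely often. Let $\cS_\infty$ be the mapping telescope of
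\[
\cS\xrightarrow{\ \cdot s_1\ }\cS\xrightarrow{\ \cdot s_2\ }\cS\longrightarrow\cdots.
\]
Its homology is $H_*(\cS)[\pi_0(\cS)^{-1}]$. By Theorem \ref{grw} there is a homology isomorphism $a_\infty:\cS_\infty\to\Omega^\infty\mathbf{A}$ whose restriction to each copy of $\cS$ is a translate of $a$. By the Atiyah--Hirzebruch spectral sequence, it also induces an isomorphism of framed bordism groups
\[
\Omega^{\fr}_{n-2}(\cS_\infty)\xrightarrow{\ \cong\ }\Omega^{\fr}_{n-2}(\Omega^\infty\mathbf{A}),
\]
component by component. So $(S^{n-2},z)$ is framed bordant to $(B,a_\infty\circ b)$, where $B$ is a closed stably framed manifold and $b$ maps $B$ into one component of $\cS_\infty$. Since $n-2\geq 1$, we can make $B$ connected by framed surgeries on $0$-spheres.

As $B$ is compact, $b$ is homotopic to a map into one of the copies of $\cS$. It then classifies a pointed bundle $(E,f)$ in $N$. By passing to a later copy we make the genus of the fiber at least two. Since $\Phi$ is invariant under translation and bordism, \eqref{class} gives
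\[
f_*[\hat E]=\Phi(B,a\circ b)=\Phi(B,a_\infty\circ b)=\Phi(S^{n-2},z)=[N].\qedhere
\]
\end{proof}

\section{Proofs of the Theorems}\label{proofs}

\subsection{Simplifying the tangent bundle}\label{tangent}

We need to represent homology classes by manifolds which are stably of rank two. The first lemma is classical.

Let $e_j$ be the exponent of the stable homotopy group $\pi_j^s$. By Serre \cite{Ser53}, this group is finite for $j\geq 1$ and has no $p$-torsion for $j<2p-3$. Hence
\[
c_n:=e_1e_2\cdots e_{n-2}
\]
is a positive integer with no prime factor larger than $(n+1)/2$.

\begin{lem}\label{framed}
For $n\geq 2$ and $\alpha\in H_n(X)$, the class $c_n\alpha$ is the image of the fundamental class of a closed connected stably parallelizable manifold.
\end{lem}

\begin{proof}
Consider the Atiyah--Hirzebruch spectral sequence for reduced framed bordism, with $E^2_{i,j}=\widetilde H_i(X;\pi_j^s)$. The differential $d^r$ maps $E^r_{n,0}$ to a subquotient of $\widetilde H_{n-r}(X;\pi^s_{r-1})$. This group is killed by $e_{r-1}$, and it vanishes for $r\geq n$ because $X$ is path-connected. So $c_n\alpha$ survives, and it is represented by a closed stably framed manifold. Framed surgeries on $0$-spheres make this manifold connected.
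\end{proof}

Recall that an oriented manifold is spin$^c$ if $w_2$ is the reduction of an integral class. Equivalently, there is an oriented plane bundle $L$ such that the difference of the tangent bundle and $L$ has a spin structure.

\begin{lem}\label{surgery}
Let $M$ be a closed connected spin$^c$ manifold of dimension $n=5$ or $6$. Then $M$ admits a map of degree one from a closed connected manifold which is stably of rank two.
\end{lem}

\begin{proof}
Let $\lambda\in H^4(\BSpin)$ be the generator with $2\lambda=p_1$. The map $\lambda:\BSpin\to K(\bZ,4)$ is $8$-connected. Hence a stable spin bundle on an $n$-manifold is trivial as soon as its class $\lambda$ vanishes.

Consider the bordism group of closed $n$-manifolds $N$ with a map $u:N\to M$, an oriented plane bundle $L$, and a spin structure on $V=TN-L$. These data give a map
\[
N\to\cB:=M\times\CP^\infty\times\BSpin.
\]
The degree of $u$ and the class
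\[
o(N)=(u,L)_*\bigl(\lambda(V)\cap[N]\bigr)\in H_{n-4}(M\times\CP^\infty)=H_{n-4}(M)\oplus H_{n-4}(\CP^\infty)
\]
are additive bordism invariants. We first find a bordism class of degree one with $o=0$.

Start with $N_0=M$, the identity map and any spin$^c$ structure. Represent the first component of $o(N_0)$ by a map $h:Z\to M$ from a closed oriented manifold of dimension $n-4\leq 2$. Let $N_1=\CP^2\times Z$, mapped to $M$ through $h$, with $L$ the pull back of $\mathcal{O}(1)$. This map has degree zero. Since $Z$ is stably parallelizable, $V$ is spin and $p_1(V)=3x^2-x^2$, where $x=c_1(L)$. As $H^4(N_1)$ is torsion free, $\lambda(V)=x^2$. So the first component of $o(N_1)$ is $h_*[Z]$. Thus $N_2=N_0-N_1$ has degree one, and the first component of $o(N_2)$ vanishes. Let $N_2'$ be $N_2$ with the map to $M$ replaced by a constant map. Then $N_2-N_2'$ has degree one and $o=0$.

The space $\cB$ has finite skeleta up to homotopy. By surgery below the middle dimension \cite[\S 3]{Kre99}, the class $N_2-N_2'$ has a representative $N$ for which $N\to\cB$ is $\lfloor n/2\rfloor$-connected. In particular $N$ is connected. Since $n-4<\lfloor n/2\rfloor$ and $\BSpin$ is $3$-connected, the map
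\[
H_{n-4}(N)\to H_{n-4}(\cB)=H_{n-4}(M\times\CP^\infty)
\]
is an isomorphism. So $o(N)=0$ implies $\lambda(V)\cap[N]=0$. By Poincar\'e duality $\lambda(V)=0$, and $V$ is stably trivial.
\end{proof}

\subsection{Proofs}\label{pf}

Theorem \ref{main} and the second part of Theorem \ref{spinc} both come from the following statement.

\begin{thm}\label{refined}
Every closed connected manifold $N$ of dimension $n\geq 1$ which is stably of rank two admits a map of degree one from a tower.
\end{thm}

\begin{proof}
We use induction on $n$. A circle is a tower, and every closed connected oriented surface admits a map of degree one from a surface of genus at least two.

Let $n\geq 3$, and take $\hat E\to B$ and $\hat E\to N$ from Proposition \ref{step}. The base $B$ is stably parallelizable, so by induction there is a map $T'\to B$ of degree one from a tower. We may assume that it is smooth. The pull back $T=T'\times_B\hat E$ is a $\Sigma_g$-bundle over $T'$ with $g\geq 2$, hence a tower. The projection $T\to\hat E$ has the same degree as $T'\to B$. Therefore $T\to\hat E\to N$ has degree one.
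\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{framed}, $c_n\alpha=u_*[N]$ for a closed connected stably parallelizable manifold $N$ and a map $u:N\to X$. Compose $u$ with the map $T\to N$ given by Theorem \ref{refined}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
Apply Proposition \ref{genustwo} to the pointed bundle given by Proposition \ref{remove}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spinc}]
(1) Let $f:T\to M$ be a map of odd degree from a tower. The tangent bundle of $T$ is a sum of oriented plane bundles and at most one trivial line bundle. So $w_2(T)$ is the reduction of the sum of their Euler classes.

Let $f_!:H^2(T)\to H^2(M)$ be the map that corresponds to $f_*$ under Poincar\'e duality. It is also defined with $\bZ/2$ coefficients, and it commutes with reduction modulo $2$. On a closed oriented $n$-manifold, $Sq^2$ acts on $H^{n-2}(-;\bZ/2)$ as multiplication by $w_2$. For $y\in H^{n-2}(M;\bZ/2)$ we therefore have
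\begin{align*}
\langle f_!w_2(T)\cup y,[M]\rangle&=\langle w_2(T)\cup f^*y,[T]\rangle=\langle f^*Sq^2y,[T]\rangle\\
&=\langle Sq^2y,[M]\rangle=\langle w_2(M)\cup y,[M]\rangle.
\end{align*}
Thus $w_2(M)=f_!w_2(T)$, and this is the reduction of an integral class.

(2) Apply Theorem \ref{refined} to the manifold given by Lemma \ref{surgery}.
\end{proof}

\section{Applications and Examples}\label{applications}

\subsection{Towers}

Gaifullin \cite{Gai13} proved that for each $n$ there is a closed connected oriented $n$-manifold $U$ such that every closed connected oriented $n$-manifold is dominated by a connected finite cover of $U$.

\begin{proof}[Proof of Theorem \ref{universal}]
By Theorem \ref{main} there is a map $T\to U$ of degree $c_n$ from a tower. Given $M$, choose a connected finite cover $U'\to U$ that dominates $M$. Then $T\times_UU'$ is a finite cover of $T$, and its projection to $U'$ has degree $c_n$. So one of its components dominates $U'$, and hence $M$.
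\end{proof}

\begin{expl}
Almost complex manifolds are spin$^c$. By Theorems \ref{four} and \ref{spinc}, every smooth complex projective surface or threefold admits a continuous map of degree one from a tower. On the other hand, the Wu manifold $W=SU(3)/SO(3)$ has dimension five, with $w_2(W)\neq 0$ and $H^2(W;\bZ)=0$. So for every $n\geq 5$ the manifold $W\times (S^1)^{n-5}$ is not spin$^c$, and all maps to it from towers of dimension $n$ have even degree.
\end{expl}

\subsection{Four-manifolds}

The next two examples show that Theorem \ref{four} is sharp, even if maps of any non-zero degree are allowed.

\begin{expl}\label{base}
Let $M$ be a closed oriented $4$-manifold with positive simplicial volume, such as a real or complex hyperbolic one \cite{Gro82}. A surface bundle over the torus is the mapping torus of a diffeomorphism of a closed $3$-manifold. Its simplicial volume is zero by a theorem of Bucher and Neofytidis \cite{BN20}, so it does not dominate $M$. A surface bundle over the sphere is dominated by its pull back to the torus under a map of degree one, so it does not dominate $M$ either. Hence two is the least genus of the base of a surface bundle that dominates $M$.
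\end{expl}

\begin{expl}\label{fiber}
Let $h>g\geq 1$. We claim that $M=\Sigma_h\times\Sigma_h$ is not dominated by any $\Sigma_g$-bundle $E$ over a closed connected surface $B$. Suppose that $f:E\to M$ has non-zero degree. Then $f_*\pi_1(E)$ has finite index in $\pi_1(M)$. The image of $\pi_1(\Sigma_g)$ in either factor is therefore a normal subgroup of a finite index subgroup of $\pi_1(\Sigma_h)$, and it has $2g$ generators. A finitely generated normal subgroup of a closed hyperbolic surface group is trivial or of finite index, and a finite index subgroup of $\pi_1(\Sigma_h)$ needs at least $2h$ generators. So both images are trivial, and $f_*$ factors through $\pi_1(B)$. Since $M$ is aspherical, $f$ factors through $B$ up to homotopy. Its degree is then zero, a contradiction.
\end{expl}

\begin{thebibliography}{EKKOS02}

\bibitem[Bay06]{Bay06} R. \.Inan\c{c} Baykur: {\it K\"ahler decomposition of $4$-manifolds}. Algebr. Geom. Topol. 6 (2006), 1239-1265.

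\bibitem[BH00]{BH00} Fedor Bogomolov and Dale Husem\"oller: {\it Geometric properties of curves defined over number fields}. MPI preprint 2000-1.

\bibitem[BN20]{BN20} Michelle Bucher and Christoforos Neofytidis: {\it The simplicial volume of mapping tori of $3$-manifolds}. Math. Ann. 376 (2020), 1429-1447.

\bibitem[BB17]{BB17} Federico Buonerba and Fedor Bogomolov: {\it Dominant classes of projective varieties}. \href{http://arxiv.org/abs/1701.08838}{\textsf{arXiv:1701.08838}}.

\bibitem[CM09]{CM09} Ralph Cohen and Ib Madsen: {\it Surfaces in a background space and the homology of mapping class groups}. Algebraic geometry, Seattle 2005, Part 1, 43-76, Proc. Sympos. Pure Math. 80, Amer. Math. Soc., 2009.

\bibitem[dJ96]{dJ96} Aise Johan de Jong: {\it Smoothness, semi-stability and alterations}. Publ. Math. IH\'ES 83 (1996), 51-93.

\bibitem[EKKOS02]{EKKOS02} Hisaaki Endo, Mustafa Korkmaz, Dieter Kotschick, Burak Ozbagci and Andr\'as Stipsicz: {\it Commutators, Lefschetz fibrations and the signatures of surface bundles}. Topology 41 (2002), 961-977.

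\bibitem[EF06]{EF06} John Etnyre and Terry Fuller: {\it Realizing $4$-manifolds as achiral Lefschetz fibrations}. Int. Math. Res. Not. 2006, Art. ID 70272.

\bibitem[FP21]{FP21} Joel Fine and Dmitri Panov: {\it Symplectic domination}. Bull. Lond. Math. Soc. 53 (2021), 100-103.

\bibitem[Gai13]{Gai13} Alexander Gaifullin: {\it Universal realisators for homology classes}. Geom. Topol. 17 (2013), 1745-1772.

\bibitem[GRW10]{GRW10} S{\o}ren Galatius and Oscar Randal-Williams: {\it Monoids of moduli spaces of manifolds}. Geom. Topol. 14 (2010), 1243-1302.

\bibitem[Gro82]{Gro82} Mikhail Gromov: {\it Volume and bounded cohomology}. Publ. Math. IH\'ES 56 (1982), 5-99.

\bibitem[Gro09]{Gro09} Mikhail Gromov: {\it Singularities, expanders and topology of maps. Part 1: Homology versus volume in the spaces of cycles}. Geom. Funct. Anal. 19 (2009), 743-841.

\bibitem[Kor02]{Kor02} Mustafa Korkmaz: {\it Low-dimensional homology groups of mapping class groups: a survey}. Turkish J. Math. 26 (2002), 101-114.

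\bibitem[KL09]{KL09} Dieter Kotschick and Clara L\"oh: {\it Fundamental classes not representable by products}. J. Lond. Math. Soc. (2) 79 (2009), 545-561.

\bibitem[Kre99]{Kre99} Matthias Kreck: {\it Surgery and duality}. Ann. of Math. (2) 149 (1999), 707-754.

\bibitem[MW07]{MW07} Ib Madsen and Michael Weiss: {\it The stable moduli space of Riemann surfaces: Mumford's conjecture}. Ann. of Math. (2) 165 (2007), 843-941.

\bibitem[Pow78]{Pow78} Jerome Powell: {\it Two theorems on the mapping class group of a surface}. Proc. Amer. Math. Soc. 68 (1978), 347-350.

\bibitem[Sak81]{Sak81} Makoto Sakuma: {\it Surface bundles over $S^1$ which are $2$-fold branched cyclic coverings of $S^3$}. Math. Sem. Notes Kobe Univ. 9 (1981), 159-180.

\bibitem[Ser53]{Ser53} Jean-Pierre Serre: {\it Groupes d'homotopie et classes de groupes ab\'eliens}. Ann. of Math. (2) 58 (1953), 258-294.

\bibitem[Tho54]{Tho54} Ren\'e Thom: {\it Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables}. Comment. Math. Helv. 28 (1954), 17-86.

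\end{thebibliography}
\end{document}
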